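# The Jones index theorem for arbitrary biadjoint functors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the growth rate of any biadjoint pair of functors between Hom-finite linear categories, over any field, lies in the Jones set {4cos²(π/N)} ∪ [4,∞]. No positivity, semisimplicity or abelian structure is assumed, and closed circles need not be scalars. We then determine exactly which values occur in finite depth, or equivalently for Frobenius extensions of finite-dimensional algebras. Above 4 they are the algebraic integers t whose conjugates all lie on or inside the ellipse through t with foci 0 and 4.

## 1. Introduction

Let k be any field. Unless stated otherwise, categories are essentially small, additive and k-linear, with finite-dimensional Hom spaces. We pass to Karoubi envelopes, so the Krull–Schmidt theorem holds. Functors are k-linear, and algebras and modules are finite-dimensional.

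Let F: 𝒜 → ℬ be a functor, let G be both left and right adjoint to F, and let P ≠ 0 be an object of 𝒜. Put

$$d_n=\dim\operatorname{Hom}\big(P,(GF)^nP\big),\qquad \operatorname{ind}(F,P)=\limsup_{n\to\infty} d_n^{1/n}.$$

We say that (F,P) has *finite depth* if the objects P, FP, GFP, … together have only finitely many indecomposable summands up to isomorphism. There are three basic examples.

* For a finite-index subfactor, the d_n are the dimensions of the higher relative commutants. The index above is the squared norm of the principal graph, which equals the Jones index in finite depth.
* For biadjoint functors between module categories, take P to be the regular module. Both functors preserve projectives, so the depth is finite. The index is the spectral radius of GF on the Grothendieck group. For a *Frobenius extension* A ⊂ A′ (one whose induction and restriction functors are biadjoint), d_n is the dimension of the n-fold product A′⊗_A⋯⊗_A A′.
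* Khovanov and Laugwitz [KL] attach a monoidal category and a self-adjoint functor to each recognizable evaluation α of nested circles. Here d_n is the dimension of their generalized Temperley–Lieb algebra TL_{α,n}. They note that a general theory of these categories is missing, and single out the non-semisimple case.

### Previous results

Jones [J] proved that the index of a subfactor lies in {4cos²(π/N)} ∪ [4,∞]. For semisimple categories the same restriction follows from Kronecker's theorem on graph norms [GHJ]. When closed circles evaluate to a scalar, it can be deduced from the classification of ideals in the Temperley–Lieb category [GW, Co].

The strongest non-semisimple result I know is due to Coulembier and Etingof [CE, §5]. They use the continuant complexes of Dyckerhoff, Kapranov and Schechtman [DKS] to prove the restriction for objects of finite tensor categories and for pivotal objects of tensor categories. Flake, Gruber and Heidersdorf [FGH] prove a related linear independence theorem for diagrams in tensor categories. Tensor categories are abelian with simple unit, so tensoring with any nonzero object is exact and faithful.

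For the categories of [KL], Howat, Laugwitz and Ray [HLR] treat semisimple algebras of region labels and prove the Gram determinant conjecture of [KL]. Agerholm and Mazorchuk [AM] posed the problem of classifying self-adjoint functors on module categories that satisfy a polynomial relation, and solved it for several relations.

For a general biadjoint pair, the matrix on the Grothendieck group need not be symmetrizable. Circles can be nonzero nilpotents, and a composite of nonzero functors can vanish. The arguments above therefore do not apply as they stand.

### New results

**Theorem A.** *For every biadjoint pair and every P ≠ 0, exactly one of the following holds.*

(a) *ind(F,P) = 4cos²(π/N) for an integer N ≥ 2. In this case the depth is finite and Σ d_n zⁿ is a rational function.*

(b) *ind(F,P) ≥ 4. In this case, for every n, the crossingless matchings of 2n points define linearly independent morphisms P → (GF)ⁿP.*

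*If the matchings are dependent for one value of n, for instance if d_n is less than the n-th Catalan number, then (a) holds with N ≤ n+1. Every value in {4cos²(π/N)} ∪ [4,∞] occurs.*

**Theorem B.** *Over any field k, the following are equivalent for a real number t > 0.*

1. *t is the index of a biadjoint pair of finite depth.*
2. *t = ind(X,B) for a symmetric algebra B and a self-adjoint endofunctor X of B-mod.*
3. *t is the index of a Frobenius extension of finite-dimensional algebras.*
4. *t = lim (dim End(W^{⊗n}))^{1/n} for a self-dual object W of a monoidal category with finitely many indecomposables.*
5. *Either t = 4cos²(π/N) with N ≥ 3, or t ≥ 4 is an algebraic integer and every conjugate t′ of t satisfies*

$$|t'|+|t'-4|\le 2t-4. \tag{1}$$

Above 4 this differs sharply from the semisimple answer. Squared norms of finite graphs are totally nonnegative and miss the interval (4, 4.026) [GHJ]. The set in Theorem B is dense in [4,∞) and contains 2+√5, whose conjugate is negative. Condition (1) is also stronger than the Perron–Frobenius condition: it excludes 1+√10.

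Both adjunctions are needed. For a square-zero extension kʳ ⊂ kʳ⊕W, the growth rate is 1 plus the spectral radius of an arbitrary nonnegative integer matrix. These numbers are dense in [2,4].

Finally, Dynkin diagrams survive below index 4 in the following form.

**Theorem C.** *Let k be algebraically closed, and let X be a self-adjoint endofunctor of A-mod with ind(X,A) < 4. Join two simple modules L, L′ when L′ occurs in the socle or the top of XL. Label this edge by the composition multiplicities ([XL:L′], [XL′:L]).*

*Every component of this graph is a Dynkin diagram of finite type or a tadpole (a path with a loop at one end). The top and socle of each XL are isomorphic and multiplicity-free. The module XL is semisimple unless [XL:L′] ≥ 2 for some neighbour L′.*

Section 2 proves that the Chebyshev polynomials of a self-adjoint functor are nonnegative along a canonical filtration. This gives Theorem A and the inequality (1). For the converse, Section 5 constructs an "ℓ-th root" of a self-adjoint functor, which turns spectral radius λ^ℓ+λ^{−ℓ} into λ+λ^{−1}.

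## 2. Chebyshev positivity

The functor X(V,W) = (GW,FV) on 𝒜×ℬ is self-adjoint. So it suffices to study a category 𝒞 with a self-adjoint endofunctor X. We then have

$$d_n=\dim\operatorname{Hom}(P,X^{2n}P)=\dim\operatorname{End}(X^nP).$$

Self-adjointness means that there are a cup η: 1 → X² and a cap ε: X² → 1 satisfying the zigzag identities (εX)(Xη) = 1 = (Xε)(ηX).

Let K(𝒞) be the split Grothendieck group, with its basis of indecomposables, and let M be the matrix of X in this basis. Define polynomials by

$$U_{-1}=0,\qquad U_0=1,\qquad U_{j+1}=xU_j-U_{j-1}.$$

Then U_j(μ+μ⁻¹) = (μ^{j+1}−μ^{−j−1})/(μ−μ⁻¹). The roots of U_j are 2cos(iπ/(j+1)) for 1 ≤ i ≤ j.

Call 𝒞 **n-regular** if, for each 0 ≤ j ≤ n, the matrix U_j(M) is nonnegative and all diagonal entries of U_j(M)² are positive. Every 𝒞 is 0-regular.

### The functors S_n and E_n

Let 𝒱 be the abelian category of linear functors from 𝒞 to finite-dimensional vector spaces. It need not be Hom-finite. Precomposition with X is an exact self-adjoint endofunctor of 𝒱, which we again denote by X. Its cup and cap diagrams are induced by the mirror-image diagrams on 𝒞. Exactness in 𝒱 is pointwise, so we may argue with elements.

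Each V ∈ 𝒱 defines a linear form on K(𝒞) by ⟨V,[Q]⟩ = dim V(Q). Say that an endofunctor Φ of 𝒱 *has class* p ∈ ℤ[x] if

$$\langle \Phi V,q\rangle=\langle V,p(M)q\rangle\quad\text{for all }V\in\mathcal V,\ q\in K(\mathcal C).$$

Thus X has class x, and classes multiply under composition. We use two observations.

* A left or right exact functor that has a class is exact, by counting dimensions.
* If 𝒞 is n-regular and Φ has class U_j with 0 ≤ j ≤ n, then Φ kills no nonzero object. Indeed, if V(Q) ≠ 0 with Q indecomposable, then ⟨Φ²V,[Q]⟩ > 0.

On 𝒱, let S_n be the quotient of Xⁿ by the images of the n−1 cups X^{n−2} → Xⁿ. Let E_n ⊂ Xⁿ be the intersection of the kernels of the n−1 caps Xⁿ → X^{n−2}. In particular S₀ = E₀ = 1 and S₁ = E₁ = X. Set S₋₁ = E₋₁ = 0.

The functor S_n is right exact and E_n is left exact. The leftmost cup and the rightmost cap give exact sequences

$$S_{n-1}\xrightarrow{a_n}XS_n\to S_{n+1}\to0,\qquad 0\to E_n\to E_{n-1}X\xrightarrow{b_n}E_{n-2}. \tag{2}$$

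Here n ≥ 0 in the first sequence and n ≥ 1 in the second.

The diagram of n nested cups gives a map 1 → XⁿXⁿ → XⁿS_n, adjoint to the projection Xⁿ → S_n. A cap on two adjacent strands of the left half creates a cup in the right half, which vanishes in S_n. We therefore obtain a map

$$v_n:1\to E_nS_n .$$

Define also

$$w_n:E_nS_n\subset E_{n-1}XS_n\to E_{n-1}S_{n+1},\qquad w_0=0.$$

**Proposition 2.1.** *If 𝒞 is n-regular, then:*

(i) *a_j is injective for 0 ≤ j ≤ n;*

(ii) *ker w_j ⊂ im v_j for 0 ≤ j ≤ n;*

(iii) *S_j and E_j have class U_j for 0 ≤ j ≤ n+1.*

Part (ii) lifts the identity U_n² = 1 + U_{n−1}U_{n+1}. The idea of using this identity comes from the determinant triangle of [DKS] and its application in [CE].

*Proof.* We use induction on n, for all 𝒞 at once. The case n = 0 is immediate.

Let n ≥ 1. By induction, S_n and E_{n−1} have classes U_n and U_{n−1}. Hence they are exact and kill no nonzero object.

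First, v_n is injective. Let V′ ⊂ V be its kernel on V. By adjunction, the map XⁿV′ → S_nV is zero. This map factors as XⁿV′ ↠ S_nV′ ↪ S_nV. So S_nV′ = 0, and therefore V′ = 0.

Now consider

$$E_{n-1}S_{n-1}\xrightarrow{\ \alpha=E_{n-1}a_n\ }E_{n-1}XS_n\xrightarrow{\ \beta=b_nS_n\ }E_{n-2}S_n .$$

By (2), ker β = E_nS_n. The zigzag identity and the definition of nested cups give, respectively,

$$\beta\alpha=w_{n-1},\qquad \alpha v_{n-1}=v_n. \tag{3}$$

Suppose α(x) = 0. Then w_{n−1}(x) = 0, so x = v_{n−1}(y) for some y by induction. Then v_n(y) = 0, so y = 0. Thus α is injective. This says E_{n−1}(ker a_n) = 0, so a_n is injective. This proves (i).

Suppose z ∈ ker w_n. Since E_{n−1} is exact, (2) gives z = α(x) for some x. Then w_{n−1}(x) = β(z) = 0. Hence x = v_{n−1}(y) and z = v_n(y) for some y. This proves (ii).

By (i) and (2), S_{n+1} has class xU_n − U_{n−1} = U_{n+1}. The category 𝒞^op has the same matrix M, so the same conclusion holds for it. Pointwise vector space duality relates the two functor categories and exchanges cups with caps, hence S_{n+1} with E_{n+1}. This proves (iii). ∎

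### The filtration

**Proposition 2.2.** *There are full X-stable subcategories 𝒞 = 𝒞₀ ⊃ 𝒞₁ ⊃ ⋯, closed under sums and summands, such that 𝒞_n is n-regular and*

$$U_{n+1}(M)\,K(\mathcal C_n)\subset K(\mathcal C_{n+1}).$$

*Proof.* Suppose 𝒞_n has been constructed, and work in its functor category. For an indecomposable Q, let L_Q = Hom(Q,−)/rad(Q,−). This functor is nonzero on Q and vanishes on all other indecomposables. Since S_{n+1} has class U_{n+1},

$$\langle L_Q,U_{n+1}(M)[Q']\rangle=\dim (S_{n+1}L_Q)(Q')\ge0 .$$

Hence U_{n+1}(M) is nonnegative on K(𝒞_n).

Let 𝒞_{n+1} consist of the sums of those indecomposables that occur in U_{n+1}(M)[Q′] for some Q′ ∈ 𝒞_n. It is X-stable because M and U_{n+1}(M) are nonnegative and commute. Being X-stable, it inherits n-regularity.

It remains to check the diagonal of U_{n+1}(M)². If Q ∈ 𝒞_{n+1} is indecomposable, then S_{n+1}L_Q ≠ 0. The map v_{n+1}: L_Q → E_{n+1}S_{n+1}L_Q is adjoint to a nonzero projection, so it is nonzero. Therefore

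$$0<\dim(E_{n+1}S_{n+1}L_Q)(Q)=\langle L_Q,U_{n+1}(M)^2[Q]\rangle. \qquad ∎$$

Identify crossingless matchings with Dyck paths in the usual way. The *height* of a matching is the maximal height of its path.

**Proposition 2.3.** *Let 𝒞 be h-regular and 0 ≠ V ∈ 𝒱. The matchings of 2n points of height at most h give linearly independent maps V → X^{2n}V.*

*Proof.* Consider paths p with steps ±1 that start at 0 and stay in [0,h]. For such a path of length m ending at j, define c_p: X^j → X^m recursively. The empty path gives the identity. If p extends p′ by an up step, put c_p = Xc_{p′}. If p extends p′ by a down step, put c_p = (Xc_{p′})∘(ηX^j). For j = 0 these maps are the matchings.

We construct subobjects Z_p⁻ ⊂ Z_p⁺ ⊂ X^mV such that c_p lands in Z_p⁺ and induces an isomorphism

$$S_jV\cong Z_p^+/Z_p^-.$$

For the empty path take 0 ⊂ V. Given the pair for p, we have XZ_p⁺/XZ_p⁻ ≅ XS_jV. Let Z ⊂ XZ_p⁺ be the preimage of im a_j. To the downward extension of p assign the pair XZ_p⁻ ⊂ Z. To the upward extension assign Z ⊂ XZ_p⁺. These pairs have the required property by (2) and the injectivity of a_j for j ≤ h.

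Order paths of equal length lexicographically, with "down" before "up". By construction, q < p implies Z_q⁺ ⊂ Z_p⁻. So for a Dyck path p, the map c_p is nonzero modulo Z_p⁻, while every c_q with q < p vanishes modulo Z_p⁻. This proves independence. ∎

## 3. Proof of Theorem A

Replace 𝒞 by the category of summands of sums of the objects XⁿP. Write ρ for spectral radius. In finite depth,

$$\lim d_n^{1/n}=\rho(M)^2. \tag{4}$$

To see this, write XⁿP = ⊕Q_i^{m_i(n)}. Then Σm_i(n)² ≤ d_n ≤ c(Σm_i(n))² for a constant c. Also (Σm_i(n))^{1/n} → ρ(M), because the vector Σ_{j≤J}M^j[P] has positive entries for large J.

**Lower bound.** Suppose 𝒞_h ≠ 0. An indecomposable Q ∈ 𝒞_h is a summand of some X^mP. Then Hom(P,X^mQ) = Hom(X^mP,Q) ≠ 0 and X^mQ ∈ 𝒞_h. So the restriction V of Hom(P,−) to 𝒞_h is nonzero.

A natural transformation c: 1 → X^{2n} acts on f ∈ V(Q) by

$$f\mapsto c_Q\circ f=X^{2n}(f)\circ c_P .$$

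If c_P = 0, it therefore acts on V by zero. Mirror reflection preserves height, so Proposition 2.3 gives:

(∗) *If 𝒞_h ≠ 0, the matchings of height at most h are linearly independent in Hom(P,X^{2n}P).*

If every 𝒞_h is nonzero, then all matchings are independent. So d_n is at least the n-th Catalan number, and (b) holds.

**The remaining case.** Let h be maximal with 𝒞_h ≠ 0, and put N = h+2. By Proposition 2.2,

$$U_{h+1}(M)\,U_h(M)\cdots U_1(M)=0 .$$

Thus every [XⁿP] is an integer combination of a fixed finite set of the classes [X^jP]. The depth is finite, and (d_n) satisfies a linear recurrence. The location of the roots of the U_j gives ρ(M) ≤ 2cos(π/N).

Conversely, by (∗), d_n is at least the number of closed walks of length 2n at an endpoint of the path graph with h+1 vertices. That graph has norm 2cos(π/N). Together with (4), this gives ind(F,P) = 4cos²(π/N).

Every matching of 2n points has height at most n. So if these matchings are dependent, then h < n, that is, N ≤ n+1.

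**All values occur.** The value 4cos²(π/N) is realized on k^{N−1}-mod by the adjacency functor of the path with N−1 vertices.

For the other values, fix a ℤ-graded vector space V with finite-dimensional components. Form a category whose objects are pairs (Y,Y′) of finite-dimensional graded spaces. A morphism (Y,Y′) → (Z,Z′) is a triple of graded maps

$$Y\to Z,\qquad Y'\to Z',\qquad Y\to Z'\otimes V,$$

and triples are composed as triangular matrices.

Tensoring on the left with the self-dual graded space k(1)⊕k(−1) is a self-adjoint functor. For P = (k,k),

$$d_n=2\binom{2n}{n}+\sum_{j}\binom{2n}{n+j}\dim V_{2j}.$$

Taking dim V_{2j} = ⌈τ^j⌉ for j ∈ ℤ gives index τ+2+τ⁻¹, for any τ ≥ 1. Taking dim V_{2j} = |j|! gives ∞. ∎

## 4. The ellipse

**Proposition 4.1.** *Suppose 𝒞 has finitely many indecomposables and ρ(M) = λ+λ⁻¹ with λ ≥ 1. Then every eigenvalue of M has the form μ+μ⁻¹ with 1 ≤ |μ| ≤ λ.*

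*Proof.* The chain 𝒞_n stabilizes at some 𝒞_∞. On K(𝒞)/K(𝒞_∞), the operator M is killed by a product of polynomials U_j. Its eigenvalues there lie in (−2,2), so they have |μ| = 1.

On K(𝒞_∞), every U_j(M) is nonnegative. Permute the basis to make M block triangular with irreducible diagonal blocks. Let M′ be one such block. It has a positive eigenvector, with eigenvalue δ ∈ [0, λ+λ⁻¹].

The matrix U_j(M′) is nonnegative and has the same positive eigenvector. Its spectral radius is therefore U_j(δ). If μ+μ⁻¹ is an eigenvalue of M′ with |μ| > 1, then

$$|\mu|=\lim_j|U_j(\mu+\mu^{-1})|^{1/j}\le\limsup_j U_j(\delta)^{1/j}\le\lambda. \qquad ∎$$

For t′ = (μ+μ⁻¹)², the parallelogram law gives

$$|t'|+|t'-4|=|\mu+\mu^{-1}|^2+|\mu-\mu^{-1}|^2=2\big(|\mu|^2+|\mu|^{-2}\big). \tag{5}$$

So when t = (λ+λ⁻¹)², inequality (1) is equivalent to λ⁻¹ ≤ |μ| ≤ λ.

In finite depth, t = ρ(M)² is an eigenvalue of the integer matrix M², and so are all its conjugates. Theorem A and Proposition 4.1 thus prove the implication 1 ⇒ 5 of Theorem B.

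Conditions 2, 3 and 4 are special cases of condition 1. For condition 4, take X = W⊗− and let P be the unit object. It remains to realize every number in condition 5.

## 5. Realization

Write D = Hom_k(−,k). An algebra A is *symmetric* if DA ≅ A as bimodules. In that case Hom_A(−,A) ≅ D.

### 5.1. Roots of a self-adjoint functor

The following construction is modelled on translation onto and off the walls for quantum sl₂ at a root of unity.

Let A be a symmetric algebra. Let W ≅ DW be an A-bimodule that is projective on each side, and put Y = W⊗_A−. Define

$$\Lambda=\begin{pmatrix}A&W\\0&A\end{pmatrix},\qquad R=\Lambda\ltimes D\Lambda .$$

The trivial extension R is symmetric. Let f₀, f₁ be the two diagonal idempotents of Λ. As A-bimodules,

$$f_iRf_i\cong A\oplus A,\qquad f_0Rf_1\cong f_1Rf_0\cong W .$$

The functor θ_i = Rf_i⊗_A− has right adjoint θ_i^* = f_iR⊗_R−. Since f_iR is projective over A, the right adjoint of θ_i^* is

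$$\operatorname{Hom}_A(f_iR,-)\cong D(f_iR)\otimes_A-\cong\theta_i .$$

So θ_i and θ_i^* are biadjoint, and

$$\theta_i^*\theta_i\cong \mathrm{Id}\oplus\mathrm{Id},\qquad \theta_i^*\theta_{1-i}\cong Y. \tag{6}$$

Fix ℓ ≥ 2. Let B = A × R^{ℓ−1} × A, with factors numbered 0,…,ℓ. This algebra is symmetric. Define X on B-mod as the direct sum of the following biadjoint pairs:

* θ₀ and θ₀^* between factors 0 and 1;
* identity functors between factors j and j+1, for 1 ≤ j ≤ ℓ−2;
* θ₁ and θ₁^* between factors ℓ and ℓ−1.

Then X is self-adjoint. For λ ≠ 0, ±1, write [j] = (λ^j−λ^{−j})/(λ−λ⁻¹).

**Lemma 5.1.** *Suppose [1],…,[ℓ] are positive real numbers. Suppose Y has a positive eigenvector u ∈ K(A-proj)⊗ℝ with eigenvalue λ^ℓ+λ^{−ℓ}. Then X has a positive eigenvector in K(B-proj)⊗ℝ with eigenvalue λ+λ⁻¹. Hence ind(X,B) = (λ+λ⁻¹)².*

*Proof.* Take the vector with component u in positions 0 and ℓ, and with component

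$$\frac{[\ell-j]}{[\ell]}\,\theta_0u+\frac{[j]}{[\ell]}\,\theta_1u$$

in position j, for 1 ≤ j ≤ ℓ−1. It is positive, because every indecomposable projective R-module is θ_iQ for some i and some indecomposable projective A-module Q.

In positions 1,…,ℓ−1, the eigenvector equation follows from [j−1]+[j+1] = [2][j]. In positions 0 and ℓ, use (6) and λ^ℓ+λ^{−ℓ} = [ℓ+1]−[ℓ−1]. The image under X has component

$$\frac{2[\ell-1]+\lambda^\ell+\lambda^{-\ell}}{[\ell]}\,u=\frac{[\ell-1]+[\ell+1]}{[\ell]}\,u=[2]\,u .$$

The last assertion follows from (4). ∎

For example, take A = k and W = k^m with m ≥ 3. We obtain every index (λ+λ⁻¹)² with λ > 1 and λ^ℓ+λ^{−ℓ} = m. These numbers are dense in [4,∞). The case m = 3, ℓ = 4 gives 2+√5.

### 5.2. Passing to a large power

Now let t > 4 satisfy condition 5, and write √t = λ+λ⁻¹ with λ > 1. Let Σ be the set of all μ such that μ+μ⁻¹ is a conjugate of √t. This finite set is stable under Galois conjugation and inversion. By (5), its elements have modulus at most λ.

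Let Σ₀ = {μ ∈ Σ : |μ| = λ} and s = |Σ₀|. The next argument is in the spirit of Boyd [Bo].

**Lemma 5.2.** *Every μ ∈ Σ₀ satisfies μ^{2s} = λ^{2s}.*

*Proof.* There are a Galois automorphism σ and a choice of sign such that φ(x) = σ(x)^{±1} sends λ to μ. The map φ is multiplicative and permutes Σ.

For ν ∈ Σ₀ we have νν̄ = λ², hence φ(ν)φ(ν̄) = μ². Both factors have modulus at most λ, so both have modulus exactly λ. Thus φ permutes Σ₀. It therefore fixes

$$\prod_{\nu\in\Sigma_0}\nu^2=\prod_{\nu\in\Sigma_0}\nu\bar\nu=\lambda^{2s}. \qquad ∎$$

Put y_m = λ^{2sm}+λ^{−2sm}, y = y₁ and 𝕂 = ℚ(y) ⊂ ℝ. Then y is an algebraic integer and y_m ∈ ℤ[y].

Any embedding σ: 𝕂 → ℂ satisfies σ(y_m) = μ^{2sm}+μ^{−2sm} for all m, for some μ ∈ Σ with |μ| ≥ 1. If σ is not the inclusion, Lemma 5.2 forces |μ| < λ. For such σ,

$$|\sigma(y_m)|<y_m\quad(m\ge1),\qquad \sigma(y_m)/y_m\to0\quad(m\to\infty). \tag{7}$$

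The next lemma adapts the cone method of Lind [Li] to a lattice with a symmetric form.

**Lemma 5.3.** *For large m there are symmetric matrices H and C, with positive integer entries, such that ρ(HC) = y_m. Moreover, either C = (1) or all diagonal entries of C are at least 2.*

*Proof.* Let f be the minimal polynomial of y, and let r be its degree. If r = 1, take C = (1) and H = (y_m). Assume r ≥ 2.

By Euler's lemma [Se, III §6], the symmetric form

$$(x,x')=\operatorname{Tr}_{\mathbb K/\mathbb Q}\big(xx'/f'(y)\big)$$

is integral and unimodular on the lattice ℤ[y]. By (7), y is the largest real root of f, so f′(y) > 0.

Extend the form to 𝕂⊗ℝ, and let e be the idempotent corresponding to the inclusion 𝕂 ⊂ ℝ. Then

$$(e,e)=1/f'(y)>0,\qquad (e,x)=x/f'(y)\quad\text{for }x\in\mathbb K .$$

The second formula shows that e lies in no rational hyperplane.

Take the cone over a compact convex neighbourhood of e, small enough that any two points of the neighbourhood pair positively. The part of this cone where (x,x) ≤ 1 is bounded. It therefore contains only finitely many nonzero lattice points, and none of them is on the ray through e. Shrink the neighbourhood to exclude them.

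Inside the resulting cone, choose a rational simplicial cone containing e. Every rational simplicial cone can be subdivided into cones spanned by subsets of lattice bases [Fu, §2.6]. Since e lies in no rational hyperplane, it is interior to a full-dimensional cone of the subdivision. We obtain a basis x₁,…,x_r of ℤ[y] such that

$$e=\sum c_ix_i\ \text{ with all }c_i>0,\qquad C_{ij}:=(x_i,x_j)>0,\qquad C_{ii}\ge2 .$$

Let x_i^* ∈ ℤ[y] be the dual basis, and put H_{ij} = (x_i^*, y_m x_j^*). Then H is symmetric and integral. The product HC is the matrix of multiplication by y_m in the basis (x_i), so ρ(HC) = y_m by (7).

Finally, as real numbers, x_i^* = f′(y)(e,x_i^*) = f′(y)c_i. By (7),

$$H_{ij}/y_m\to x_i^*x_j^*/f'(y)=f'(y)\,c_ic_j>0 .$$

So H has positive entries for large m. ∎

### 5.3. End of the proof of Theorem B

Let t > 4 be as above, and take m, H, C from Lemma 5.3. We first build a symmetric algebra A with Cartan matrix C.

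If C = (1), take A = k. Otherwise, give A a basis consisting of:

* orthogonal idempotents e_i with sum 1;
* elements z_i ∈ e_iAe_i;
* elements g_{ij}^a ∈ e_iAe_j, for 1 ≤ a ≤ C_{ij}−2δ_{ij}.

Set g_{ij}^a g_{ji}^a = z_i, and let all other products of g's and z's vanish. The linear form sending each z_i to 1 and the other basis elements to 0 is a nondegenerate trace. Hence A is symmetric, and dim e_iAe_j = C_{ij}.

Put

$$W=\bigoplus_{i,j}(Ae_i\otimes_k e_jA)^{\oplus H_{ij}} .$$

This bimodule is projective on each side, and W ≅ DW because H is symmetric. The matrix of Y = W⊗_A− on projectives is HC. It has positive entries and spectral radius y_m.

Apply Lemma 5.1 with ℓ = 2sm. We obtain a symmetric algebra B and a self-adjoint X with ind(X,B) = t. **This is condition 2.**

Write X = W′⊗_B−, so that W′ is a self-dual object in the category of B-bimodules. The functor Xⁿ is a direct sum over walks of length n on {0,…,ℓ}. A walk avoiding 0 and ℓ contributes an identity functor between two copies of R-mod. By (6), any other walk contributes a sum of functors θ_iY^aθ_j^*, where one or both outer factors may be absent.

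Each Y^a is given by a sum of copies of the bimodules A and Ae_p⊗e_qA. So the tensor powers of W′ have only finitely many indecomposable summands. These summands generate a monoidal category with finitely many indecomposables.

As in the proof of (4), dim End(W′^{⊗n}) is bounded above and below by positive multiples of (dim W′^{⊗n})² = (dim XⁿB)². Its growth rate is therefore t. **This is condition 4.**

Since X has a positive eigenvector with positive eigenvalue, W′ = XB is a projective generator of B-mod. Let B′ = End_B(W′)^op. The right action on W′ gives an algebra map B → B′.

The functor Hom_B(W′,−): B-mod → B′-mod is an equivalence. Its composite with restriction to B is the right adjoint of X, which is X itself. Hence restriction has isomorphic left and right adjoints. The faithful module XB is restricted from B′, so B → B′ is injective. Thus B ⊂ B′ is a Frobenius extension. Induction followed by restriction is X², so its index is t. **This is condition 3.**

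For t = 4cos²(π/N) with N ≥ 3, use the adjacency functor of the path on B = k^{N−1}. For t = 4, use B = k and X = Id⊕Id. Conditions 2 and 4 are then clear, and condition 3 follows by the same argument. ∎

## 6. Proof of Theorem C

By adjunction, the matrix of X on simple modules is the transpose of its matrix on projectives. So it has spectral radius less than 2.

Write L → L′ if Hom(L′,XL) ≠ 0. Since Hom(L′,XL) = Hom(XL′,L), the multiplicity of L′ in the socle of XL equals the multiplicity of L in the top of XL′. This number is at most each of [XL:L′] and [XL′:L]. The spectral bound forces it to be at most 1. So tops and socles are multiplicity-free, and both labels on each edge are positive.

Let M⁰ be the matrix of labels on one component. Then ρ(M⁰) < 2. If the component has no loop, 2−M⁰ is an indecomposable generalized Cartan matrix that sends a positive vector to a positive vector. It is therefore of finite type [Ka, Theorems 4.3 and 4.8].

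If the component has a loop, the same argument applies to its bipartite double cover, which is connected. This cover has an involution without fixed vertices, so it is of type A_{2r}. The component is then a tadpole. In all cases a component is a tree, apart from a possible loop of multiplicity one, and has at most one multiple edge.

We use the following observation.

(†) *If XL is not semisimple, there is an arrow L → L″ such that either L″ ↛ L or [XL:L″] ≥ 2.*

Indeed, choose a simple submodule L″ of rad XL. Then L → L″. If also L″ → L, then L″ occurs in the top of XL as well, so it occurs at least twice.

Suppose there is a one-way arrow L → L′. Then L occurs in the top of XL′ but not in its socle, so XL′ is not semisimple. By (†), there is an arrow L′ → L″ that is one-way or lies on a multiple edge. Here L″ is different from both L and L′.

Continuing in the finite tree, we reach a multiple edge on the L′ side of the original edge. The same argument in the opposite category gives a multiple edge on the L side. This is impossible.

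So all arrows are two-way, and each XL has isomorphic top and socle. The last assertion of the theorem now follows from (†). ∎

**Example.** Different components can be linked through the middle layers of the modules XL. Apply Lemma 5.1 with A = W = k and λ = e^{iπ/(3ℓ)}. The index is 4cos²(π/(3ℓ)).

The graph consists of two paths with ℓ vertices, each ending in a double edge. The module Rf_i is uniserial with composition factors i, 1−i, i, and its middle factor lies in the other component. So the matrix of X is irreducible but not symmetrizable. The ADE classification therefore fails for the full matrix, in every characteristic. We do not classify all such linkings.

## 7. Two applications

**Corollary 7.1.** *Let α ≠ 0 be a recognizable circular series in the sense of [KL], over any field. Exactly one of the following holds.*

* *The Temperley–Lieb diagrams are linearly independent in TL_{α,n} for every n.*
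* *The additive Karoubi envelope of 𝕌_α has finitely many indecomposables, the series Σ dim TL_{α,n} zⁿ is rational, and (dim TL_{α,n})^{1/n} → 4cos²(π/N) for some N ≥ 2.*

*Proof.* Recognizability says that 𝕌_α is Hom-finite. Apply Theorem A to tensoring with the generating object, with P the unit object, and use (4). ∎

This holds whether or not α is spherical and whether or not End(**1**) is semisimple. The same proof applies to every planar algebra with finite-dimensional box spaces.

**Corollary 7.2.** *Let Φ: Dᵇ(Z) → Dᵇ(Z′) be a nonzero Fourier–Mukai functor between smooth complex projective varieties of equal dimension with trivial canonical bundles. Let Ψ be its right adjoint, and let h be the categorical entropy of ΨΦ. Then*

$$e^h\in\{4\cos^2(\pi/N)\}\cup[4,\infty).$$

*Proof.* The left and right adjoints of Φ have the same kernel, so Φ and Ψ are biadjoint. They remain biadjoint on the Hom-finite orbit categories with morphism spaces ⊕_i Hom(−,−[2i]).

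Let T be a split generator of Dᵇ(Z), and put P = T⊕T[1]. Then

$$d_n=2\sum_i\dim\operatorname{Hom}\big(T,(\Psi\Phi)^nT[i]\big).$$

By [DHKK, Theorem 2.6], the exponential growth rate of this sum is e^h. Now apply Theorem A. ∎
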